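# The corona theorem fails on the infinite polydisc, and the cluster value problem has a negative answer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the two-function corona constants of the polydisc $\mathbb D^N$ grow at least like a power of $N$. Using a version with parameters of an interpolation argument of Alves and Carando, we deduce that the corona theorem fails on the ball of every Banach space without finite cotype. On the ball of $c_0$, a single pair of corona data has a common zero in every fiber of the spectrum. We also show that every infinite-dimensional Banach space has an almost isometric renorming for which the cluster value theorem fails.

## 1. Introduction

All Banach spaces are complex, and $B_X$ is the open unit ball of $X$. Let $H^\infty(B_X)$ be the algebra of bounded holomorphic functions on $B_X$, and let $A_u(B_X)$ be the subalgebra of uniformly continuous ones.

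The *corona theorem* for either algebra asserts that point evaluations are dense in its spectrum. Equivalently, whenever $\inf\sum_{i=1}^m|f_i|>0$, the equation $\sum f_ig_i=1$ is solvable in the algebra.

For $z\in\overline B_{X^{**}}$, the *fiber* $M_z$ consists of the characters $\varphi$ with $\varphi|_{X^*}=z$. The *cluster set* $Cl(f,z)$ consists of the limits of $f$ along nets in $B_X$ converging weak-star to $z$. The *cluster value theorem* asserts that
$$Cl(f,z)=\hat f(M_z)\qquad\text{for all } f \text{ and } z.$$
It follows from the corona theorem. The cluster value problem asks whether it holds for every Banach space.

### Previous results

Carleson [4] proved the corona theorem for the disc. It fails on Cole's Riemann surface (see [8]) and on certain smooth pseudoconvex domains, by Sibony [15] and Fornæss–Sibony [7]. On a fixed polydisc, solutions exist in $H^p$ for finite $p$ [12].

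Aron, Carando, Gamelin, Lassalle and Maestre [2] proved the cluster value theorem for $H^\infty(B_{c_0})$ and for $A_u(B_{\ell_2})$. They also proved it at the origin for $A_u(B_X)$ when $X$ has a shrinking 1-unconditional basis. Johnson and Ortega Castillo proved it for $H^\infty(B_{C(K)})$ with $K$ scattered [9], and reduced the general problem to $\ell_1$-sums of finite-dimensional spaces [10]. A variant, the polynomial cluster value problem [14], was reduced to the same class in 2025 [13]. A further positive claim, made in [3], is discussed below.

To my knowledge, no Banach space was known whose ball fails the corona theorem or either form of the cluster value theorem.

### New results

**Theorem A.** There are $\delta,c>0$ with the following property. For every $N$ there are $f_1,f_2\in H^\infty(\mathbb D^N)$ with $\delta\le |f_1|+|f_2|\le1$ such that every holomorphic solution of $f_1g_1+f_2g_2=1$ satisfies
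$$\max(\|g_1\|_\infty,\|g_2\|_\infty)\ge cN^c.$$

**Theorem B.** Let $X$ be a Banach space without finite cotype. Then there are $f_1,f_2\in H^\infty(B_X)$ with $\inf(|f_1|+|f_2|)>0$ that generate a proper ideal. For $X=c_0$, they can be chosen so that $\hat f_1,\hat f_2$ have a common zero in $M_z$ for every $z\in\overline B_{\ell_\infty}$.

Theorem B involves no renorming. It covers $c_0$, $\ell_\infty$, $C[0,1]$, every infinite-dimensional $C^*$-algebra, and the reflexive space $(\bigoplus_n\ell_\infty^n)_{\ell_2}$. Together with [2], it shows that the cluster value theorem does not imply the corona theorem.

Call a norm *$\varepsilon$-close* to another if their ratio lies between $(1+\varepsilon)^{-1}$ and $1+\varepsilon$.

**Theorem C.** For every $\varepsilon>0$ there are an $\varepsilon$-close norm on $\ell_2$, a continuous 2-homogeneous polynomial $Q$, and $\delta>0$ such that, for both $A_u$ and $H^\infty$ of the new ball,
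$$Cl(Q,0)\subset(1-\delta)\overline{\mathbb D},\qquad \hat Q(M_0)=\overline{\mathbb D}.$$

**Theorem D.** For every $\varepsilon>0$, every infinite-dimensional Banach space has an $\varepsilon$-close norm for which $H^\infty$ of the ball fails the cluster value theorem, and hence the corona theorem. For such a renorming of $c_0$, the polynomial cluster value theorem also fails.

These results do not decide the corona problem in a fixed finite dimension, or on the ball of $\ell_2$ with its usual norm.

### A conflict with the literature

Theorem C contradicts [3, Theorem 1.1], which states the cluster value theorem for $A_u(B_X)$ whenever $X^*$ has the bounded approximation property. I refer to the arXiv version of [3].

The gap is in the implication (ii)⇒(iii) of Lemma 2.2 there. Condition (ii) requires a lower bound on *every* $U$-bounded set, but it is applied after checking that bound on only one set $A$. The resulting Theorem 2.1 of [3] already fails for $X=\mathbb C$ and $A$ the unit circle: evaluation at $0$ is dominated by the supremum on $A$, but no net in $A$ tends to $0$. The argument in [3] does give an inclusion into the cluster set taken over a *larger* ball, which is consistent with Theorem C.

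### Method

Alves and Carando [1] construct functions that behave badly at every point. They prescribe values on a sequence that approaches the sphere fast enough to be interpolating, yet clusters weak-star everywhere. We replace the points of that sequence by finite-dimensional sets, and prescribe on the $j$-th set a Bézout equation that becomes harder as $j\to\infty$. The interpolation also controls the range of the function off these sets, which preserves the corona condition.

Assembling a counterexample from pieces with unbounded corona constants goes back to Cole [8]. Our pieces come from well separated sets of sign vectors that polynomials of low degree cannot distinguish. This kind of indistinguishability is a familiar device in the theory of pseudorandomness.

Throughout, $|\cdot|$ is the maximum norm on $\mathbb C^d$, and $F\cdot G=F_1G_1+F_2G_2$.

## 2. Separated sets with equal moments

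**Lemma 1.** There are $\kappa>0$ and $n_0$ such that for each $n\ge n_0$ there are disjoint nonempty sets $S_1,\dots,S_7\subset\{\pm1\}^n$ and probability measures $\nu_j$ on $S_j$ satisfying:

(a) $|\langle\sigma,\sigma'\rangle|\le n/100$ for distinct $\sigma,\sigma'\in\bigcup_jS_j$.

(b) If $P$ is a polynomial of degree at most $\kappa n$, then $\int P\,d\nu_j$ does not depend on $j$. In particular, this holds for every function of at most $\kappa n$ coordinates.

*Proof.* Let $S$ be a maximal set with the property in (a). By Hoeffding's inequality, for fixed $\sigma$ the proportion of sign vectors $\sigma'$ with $|\langle\sigma,\sigma'\rangle|>n/100$ is at most $2e^{-n/20000}$. Hence $|S|\ge\frac12e^{n/20000}$.

Choose $0<\kappa<1$ with $\kappa\log(e/\kappa)<1/20000$. Send each $\sigma\in S$ to
$$\Big(\prod_{i\in I}\sigma_i\Big)_{|I|\le\kappa n}\in\mathbb R^d,\qquad\text{where } d\le(e/\kappa)^{\kappa n}.$$
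For large $n$ we have $|S|\ge6(d+1)+1$. Tverberg's theorem [16] says that any family of at least $(q-1)(d+1)+1$ points of $\mathbb R^d$ splits into $q$ parts whose convex hulls have a common point. Take $q=7$. The convex coefficients of the common point define the measures $\nu_j$. ∎

## 3. Finite polydiscs

Put $\gamma=\cosh(0.15)>1.01125$, and define
$$\Delta=\{z\in\overline{\mathbb D}^2:\ |z_1|\le e^{-0.21}\ \text{ or }\ |z_2|\le1.011\,|z_1|\},\qquad p=e^{-0.205}(1,\gamma).$$
The set $\Delta$ is compact and $p\notin\Delta$. Also $\beta\Delta\subset\Delta$ whenever $|\beta|\le1$.

**Proposition 2.** For each $n\ge n_0$ there are $N\le2^{n+1}$ and a holomorphic map $F:\mathbb D^N\to\Delta$ such that every holomorphic solution of $(F-p)\cdot G=1$ satisfies
$$\|G\|_\infty\ge\tfrac13\exp\big(\lfloor\kappa n/5\rfloor/200\big).$$

*Proof.* We use only $S_1$ and $S_2$ from Lemma 1. Let $\Omega\subset\mathbb C^N$ be the product domain with coordinates

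- $\xi_\sigma$ for $\sigma\in S_1$, where $0<\operatorname{Re}\xi_\sigma<1$;
- $\eta_\sigma$ for $\sigma\in S_2$, where $\operatorname{Re}\eta_\sigma>0$;
- $\zeta_\sigma$ for $\sigma\in\{\pm1\}^n$, where $\operatorname{Re}\zeta_\sigma>0$.

Then $N\le2^{n+1}$, and $\Omega$ is biholomorphic to $\mathbb D^N$, so we may work on $\Omega$. Define a linear map $L=(w,y):\mathbb C^N\to\mathbb C\times\mathbb C^n$ by
$$w=\sum\xi_\sigma+3\sum\eta_\sigma+5\sum\zeta_\sigma,\qquad y=\sum\xi_\sigma\sigma+2\sum\eta_\sigma\sigma+\sum\zeta_\sigma\sigma .$$
It has real coefficients. It is onto, because the vectors $(5,\sigma)$ span. Set
$$W=e^{-w/10},\qquad R=\frac1n\sum_{i=1}^n\cosh(y_i/10),\qquad F=(W,WR).$$

**Step 1: $F(\Omega)\subset\Delta$.** Write $u=\operatorname{Re}w$ and $v=\operatorname{Re}y$. Since $|v_i|\le u$ and $|\cosh z|\le\cosh(\operatorname{Re}z)$, we have $|F|\le1$. It remains to show that $u\le2.1$ implies $|R|\le1.011$.

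Assume $u\le2.1$. Put $b_\sigma=\operatorname{Re}\xi_\sigma$ on $S_1$ and $b_\sigma=2\operatorname{Re}\eta_\sigma$ on $S_2$. Put also $s=\sum\operatorname{Re}\zeta_\sigma$ and $u'=u-5s$. Since $\operatorname{Re}\xi_\sigma<1$ and $\operatorname{Re}\eta_\sigma\le0.7$,
$$\sum b_\sigma\le u',\qquad \sum b_\sigma^2\le u'.$$
Use the normalized Euclidean norm $\|v\|^2=\frac1n\sum v_i^2$, and let $v'=\sum b_\sigma\sigma$. Lemma 1(a) gives $\|v'\|^2\le u'+(u')^2/100$. Moreover $\|v'\|\le u'$ and $\|v-v'\|\le s$. As $2u'+s\le 2u<5$, we obtain
$$\|v\|^2\le u'+\frac{(u')^2}{100}+(2u'+s)s\le u+\frac{u^2}{100}<2.15.$$
For $|t|\le0.21$ we have $\cosh t\le1+0.51t^2$. Therefore
$$|R|\le1+\frac{0.51\cdot2.15}{100}<1.011.$$

**Step 2: averaging a solution.** Suppose a solution with $\|G\|_\infty\le M<\infty$ exists. The set of all such solutions is convex, and by Montel's theorem it is compact for locally uniform convergence. The abelian group
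$$\{it:\ t\in\mathbb R^N,\ Lt\in20\pi\mathbb Z^{1+n}\}$$
acts on $\Omega$ by translations preserving $F$. By the Markov–Kakutani fixed point theorem, we may assume that $G$ is invariant under this group.

The derivatives of $G$ then vanish along $i(\ker L\cap\mathbb R^N)$, and so, by holomorphy, along $\ker L$. The fibers of $L$ in $\Omega$ are convex. Thus $G=(g_1,g_2)\circ L$, where $g_1,g_2$ are holomorphic on the tube
$$L(\Omega)=C+i\mathbb R^{1+n},\qquad C=L(\Omega\cap\mathbb R^N),$$
and have period $20\pi i$ in each variable.

The set $C$ is open and convex. Its closure contains the points
$$(1,\sigma)\quad(\sigma\in S_1),\qquad(3,2\sigma)\quad(\sigma\in S_2).\tag{1}$$
Its closure also contains the cone generated by all the vectors $(5,\sigma)$, namely $\{(u,v):5\max_i|v_i|\le u\}$. Hence $C$ contains the interior of that cone.

**Step 3: the coefficients have low degree.** Put $U=g_1+\gamma g_2$, so that $|U|\le3M$. By periodicity, $U$ has a Laurent expansion
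$$U(w,y)=\sum_{k\in\mathbb Z,\ \alpha\in\mathbb Z^n}c_{k,\alpha}\,e^{(-kw+\langle\alpha,y\rangle)/10},$$
where $\langle\alpha,y\rangle=\sum\alpha_iy_i$. Cauchy's estimates give
$$|c_{k,\alpha}|\le3Me^{(ku-\langle\alpha,v\rangle)/10}\qquad\text{for }(u,v)\in\overline C.$$
Take $(u,v)=t(5,\sigma)$ with $\sigma_i\alpha_i=|\alpha_i|$, and let $t\to\infty$. This shows that $c_{k,\alpha}=0$ unless $\sum|\alpha_i|\le5k$. Hence
$$U(w,y)=\sum_{k\ge0}W^kU_k(y),$$
where $U_k$ is a finite sum of exponentials, each involving at most $5k$ coordinates. Cauchy's estimate in $W$ alone, extended by continuity, gives
$$|U_k(y)|\le3Me^{ku/10}\qquad\text{whenever }(u,\operatorname{Re}y)\in\overline C.\tag{2}$$

**Step 4: three lines.** Let $k=\lfloor\kappa n/5\rfloor$. By Lemma 1(b), for every $\tau\in\mathbb C$,
$$h(\tau):=\int U_k(\tau\sigma)\,d\nu_1(\sigma)=\int U_k(\tau\sigma)\,d\nu_2(\sigma).$$
The function $h$ is entire and bounded on vertical strips. By (1) and (2), the first integral gives $|h|\le3Me^{k/10}$ on $\operatorname{Re}\tau=1$. The second gives $|h|\le3Me^{3k/10}$ on $\operatorname{Re}\tau=2$. The three lines theorem yields
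$$|h(3/2)|\le3Me^{0.2k}.\tag{3}$$

On the other hand, let $\sigma$ be any sign vector and let $\operatorname{Re}w>15/2$. The point $(w,\frac32\sigma)$ lies in the tube, and $R=\gamma$ there. So $F-p=(W-p_1)(1,\gamma)$ at this point, and the Bézout equation becomes
$$U(w,\tfrac32\sigma)=\frac1{W-p_1}=-\sum_{m\ge0}p_1^{-m-1}W^m.$$
Thus $h(3/2)=-p_1^{-k-1}$, whose modulus is at least $e^{0.205k}$. Comparison with (3) gives $3M\ge e^{k/200}$. ∎

**Proof of Theorem A.** For large $N$, apply Proposition 2 with $n=\lfloor\log_2N\rfloor-1$. Add dummy variables, and take $(f_1,f_2)=(F-p)/4$ and $\delta=\operatorname{dist}(p,\Delta)/4$. Fixing the dummy variables in a solution gives the required lower bound. For the finitely many remaining $N$, use $(f_1,f_2)=(1,0)$ and decrease $c$. ∎

## 4. Interpolation with parameters

The next lemma replaces the interpolating sequences of [1]. The functions $\beta_j$ in its proof play the role of P. Beurling's interpolation functions.

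Given $0<\theta<1$, call a sequence $t_j=1-A_j^{-2}$, $j\ge1$, *$\theta$-rapid* if
$$A_1\ge2,\qquad A_{j+1}\ge A_j^3,\qquad\sum_jA_j^{-1/9}\le\theta.$$
Such a sequence can be chosen to tend to $1$ as fast as we please.

**Lemma 3.** Let $(t_j)$ be $\theta$-rapid. Let $\ell_j\in X^*$ have norm at most $1$, and let $E_j\subset B_X$ be sets such that, for $x\in E_j$,
$$\ell_j(x)=t_j,\qquad\|x\|\le\frac{1+t_j}2,\qquad|\ell_i(x)|\le t_{j-1}\quad(i<j).\tag{4}$$
Given holomorphic maps $F^{(j)}:B_X\to\overline{\mathbb D}^d$, there is a bounded holomorphic map $F:B_X\to\mathbb C^d$ such that:

(i) $\sup_{E_j}|F-F^{(j)}|\to0$.

(ii) For each $x\in B_X$ there are an index $m$ and a scalar $|\beta|\le1$ with $|F(x)-\beta F^{(m)}(x)|\le\theta$.

*Proof.* The series
$$h=\sum_i\frac1{A_i(1-\ell_i)}$$
converges uniformly on smaller balls, and $\operatorname{Re}h>0$. On $E_j$, with $j\ge2$, its $j$-th term equals $A_j$. By (4), the earlier terms have total modulus at most $A_{j-1}^2\le A_j^{2/3}$. The later terms have total modulus at most $2A_j^2\sum_{i>j}A_i^{-1}\le4/A_j$. Therefore
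$$\sup_{E_j}|h/A_j-1|\to0.\tag{5}$$

Define
$$\beta_j=\frac{h}{h+A_j^{2/3}}\cdot\frac{A_j^{4/3}}{h+A_j^{4/3}},\qquad F=\sum_j\beta_jF^{(j)}.$$
Since $\operatorname{Re}h>0$,
$$|\beta_j|\le\min\{1,\ |h|A_j^{-2/3},\ A_j^{4/3}/|h|\}.$$
In particular the series for $F$ converges uniformly on smaller balls.

Given $x$, let $m$ be the least index with $|h(x)|\le A_m^{5/3}$. For $i<m$ we get $|\beta_i(x)|\le A_i^{-1/3}$. For $i>m$ we have $|h(x)|\le A_i^{5/9}$. In both cases,
$$|\beta_i(x)|\le A_i^{-1/9}\qquad(i\ne m).\tag{6}$$
This proves (ii) and the boundedness of $F$.

By (5), we have $m=j$ on $E_j$ for large $j$. Also $\sup_{E_j}|1-\beta_j|\to0$, and $\sup_{E_j}|\beta_i|\to0$ for each fixed $i$. Dominated convergence, using (6), gives $\sup_{E_j}\sum_{i\ne j}|\beta_i|\to0$. This proves (i). ∎

## 5. Proof of Theorem B

By Proposition 2, there are holomorphic maps $\Phi_j:\mathbb D^{N_j}\to\Delta$ such that $(\Phi_j-p)\cdot G=1$ has no holomorphic solution bounded by $2j$. By Montel's theorem, it also has no such solution on $t\mathbb D^{N_j}$ when $t<1$ is close enough to $1$. Put $\theta=\operatorname{dist}(p,\Delta)/2$. Choose a $\theta$-rapid sequence $(t_j)$ such that, for each $j$, there is no such solution on $t_j\mathbb D^{N_j}$.

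**The construction.** Suppose we have linear contractions $(\ell_j,P_j):X\to\ell_\infty^{1+N_j}$ and affine maps $\psi_j:\mathbb C^{N_j}\to X$ such that
$$P_j\psi_j=\mathrm{id},\qquad\text{and the sets }E_j=\psi_j(t_j\mathbb D^{N_j})\text{ satisfy (4)}.\tag{7}$$
Apply Lemma 3 to $F^{(j)}=\Phi_j\circ P_j$, and set $f=(f_1,f_2)=F-p$. By (ii) and the inclusion $\beta\Delta\subset\Delta$, every value of $F$ is within $\theta$ of $\Delta$. Thus $|f|\ge\theta$ on $B_X$.

We claim that for every $G\in H^\infty(B_X)^2$,
$$\sup_{E_j}|1-f\cdot G|\ge\tfrac14\qquad\text{for all large }j.\tag{8}$$
If not, then by (i) there is $j\ge\|G\|_\infty$ for which the function $q=(\Phi_j-p)\cdot(G\circ\psi_j)$ satisfies $|1-q|\le\frac12$ on $t_j\mathbb D^{N_j}$. Then $(G\circ\psi_j)/q$ is a solution bounded by $2j$ on that polydisc, contrary to the choice of $t_j$.

This proves (8), so $f_1,f_2$ generate a proper ideal. It remains to arrange (7).

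**Spaces without finite cotype.** By the Maurey–Pisier theorem [5, Theorem 14.1], a space without finite cotype contains $(1+\varepsilon)$-isomorphic copies of $\ell_\infty^N$ for all $N$ and all $\varepsilon>0$.

Proceed by induction on $j$. The subspace $Y=\bigcap_{i<j}\ker\ell_i$ has finite codimension, so it has no finite cotype. Choose a linear map $T:\ell_\infty^{1+N_j}\to Y$ with
$$|z|\le\|Tz\|\le\frac{1+t_j}{2t_j}|z|.$$
Applying Hahn–Banach to each coordinate, extend $T^{-1}$ to a contraction $(\ell_j,P_j)$ on $X$. Then $\psi_j(z)=T(t_j,z)$ satisfies (7).

**Every fiber for $c_0$.** Take a dense sequence $(x_j')$ of finitely supported vectors in $B_{c_0}$. Put $x_j=t_{j-1}x_j'$, where $t_0=0$. Every tail of $(x_j)$ is dense in $B_{c_0}$.

Choose pairwise disjoint sets $I_j$ of $1+N_j$ integers, all greater than $j$, with $I_j$ disjoint from the support of $x_j$. Let $(\ell_j,P_j)$ be the coordinate projection onto $I_j$. Let $\psi_j(z)$ be $x_j$ plus the vector $(t_j,z)$ placed on $I_j$. Then (7) holds.

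Fix $z\in\overline B_{\ell_\infty}$. By Goldstine's theorem and weak-star metrizability, some subsequence $x_{j_k}$ converges weak-star to $z$. Since $\min I_j\to\infty$, for each $x^*\in\ell_1$ we have
$$\sup_{x\in E_{j_k}}|x^*(x)-z(x^*)|\to0.$$
By (8), there can therefore be no identity
$$1=f\cdot G+\sum_{i=1}^m\big(x_i^*-z(x_i^*)\big)h_i$$
with $G$ and the $h_i$ bounded and holomorphic. So $f_1$, $f_2$ and all the functions $x^*-z(x^*)$ lie in one maximal ideal. Its character belongs to $M_z$ and annihilates $f_1$ and $f_2$. ∎

## 6. Proof of Theorem C

Fix $0<a<1/2$. Write the elements of the Hilbert space
$$H=\mathbb C\oplus_2\Big(\bigoplus_{n\ge n_0}\ell_2^n\Big)_{\ell_2}$$
as $x=(\lambda,y)$, and regard $\lambda$ also as a linear functional. Put $Q(x)=\sum_iy_i^2$, and let $H_n=\mathbb C\oplus\ell_2^n\subset H$.

Divide the unit circle into seven equal closed arcs $\Gamma_j$ with midpoints $\omega_j$. On $\Gamma_j$ we have $|\omega-\omega_j|\le\pi/7<1/2$. Using the sets of Lemma 1 in dimension $n$, define
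$$\Sigma_n=\bigcup_{j=1}^7\{(a\omega,\sigma/\sqrt n):\ \omega\in\Gamma_j,\ \sigma\in S_j\}\subset H_n.$$
Note that $Q=1$ on $\Sigma_n$. Define a probability measure $\mu_n$ on $\Sigma_n$ by choosing $\omega$ uniformly on the circle and then, if $\omega\in\Gamma_j$, choosing $\sigma$ according to $\nu_j$.

Let $D$ be the closed absolutely convex hull of $(1-a)\overline B_H\cup\bigcup_n\Sigma_n$. Then
$$(1-a)\overline B_H\subset D\subset(1+a)\overline B_H.$$
Let $Z$ be $H$ with the norm whose closed unit ball is $D$. For small $a$ this norm is $\varepsilon$-close to the Hilbert norm.

**Lemma 4.**

(a) We have $|Q|\le1$ on $D$. There is $0<\delta<1$ such that $|Q|\le1-\delta$ on $D\cap\{|\lambda|\le\delta\}$.

(b) Let $g$ be holomorphic and bounded by $M$ on a neighborhood in $H_n$ of $\{\zeta x:|\zeta|<1,\ x\in\Sigma_n\}$. Then for $|r|<1$,
$$\Big|\int\lambda(x)g(rx)\,d\mu_n(x)\Big|\le\frac{M|r|^{\kappa n}}{1-|r|}.$$

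*Proof.* (a) On $D$ we have $|Q(x)|\le\|y\|_2^2\le1$.

First consider a finite combination $(\lambda,y)=\sum_k\alpha_k(a\omega^{(k)},v_k)$ of points of $\bigcup\Sigma_n$, with $\sum|\alpha_k|\le1$. For each vector $v$ that occurs, put
$$m_v=\sum_{v_k=v}|\alpha_k|,\qquad c_v=\sum_{v_k=v}\alpha_k,\qquad d_v=\sum_{v_k=v}\alpha_k\omega^{(k)}.$$
The numbers $\omega^{(k)}$ attached to $v$ all lie in one arc $\Gamma_j$, so $|d_v-\omega_jc_v|\le m_v/2$. Since $\sum_vd_v=\lambda/a$, we also have $|d_v|\le|\lambda|/a+1-m_v$. Hence
$$|c_v|\le\frac{|\lambda|}a+1-\frac{m_v}2\le\frac{|\lambda|}a+1-\frac{|c_v|}2.$$
Distinct vectors $v$ are unit vectors with inner products at most $1/100$ in modulus. Consequently
$$\|y\|_2^2\le\max_v|c_v|+\frac1{100}\le\frac23\Big(1+\frac{|\lambda|}a\Big)+\frac1{100}.\tag{9}$$

If no $\delta$ worked, there would be a sequence in $D$ with $\lambda\to0$ and $\|y\|_2\to1$. By density, we may take its terms of the form $(1-s)x_0+s(\lambda_1,y_1)$. Here $0\le s\le1$, $\|x_0\|_H\le1-a$, and $(\lambda_1,y_1)$ is a finite combination as above. The inequality
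$$\|y\|_2\le(1-s)(1-a)+s\|y_1\|_2$$
forces $s\to1$ and $\|y_1\|_2\to1$. It follows that $\lambda_1\to0$, contradicting (9).

(b) Let $P$ be a polynomial on $H_n$ of degree at most $\kappa n$. For each fixed $\omega$, Lemma 1(b) allows us to replace $\nu_j$ by $\nu_1$. Thus
$$\int\lambda P\,d\mu_n=\iint a\omega\,P(a\omega,\sigma/\sqrt n)\,\frac{|d\omega|}{2\pi}\,d\nu_1(\sigma)=0.$$
Let $P_k$ be the $k$-homogeneous Taylor term of $g$ at $0$. For $x\in\Sigma_n$, expanding $\zeta\mapsto g(\zeta x)$ on the disc gives $g(rx)=\sum r^kP_k(x)$ with $|P_k(x)|\le M$. Only the terms with $k>\kappa n$ contribute to the integral, and the estimate follows. ∎

**Proof of Theorem C.** Along any weakly null net, $\lambda\to0$. So Lemma 4(a) gives $Cl(Q,0)\subset(1-\delta)\overline{\mathbb D}$.

Fix $r\in\mathbb D$. Suppose that $Q-r^2$ and $Z^*$ generate the unit ideal of $H^\infty(B_Z)$. Then
$$1=(Q-r^2)g_0+\lambda g+\sum_{i=1}^my_i^*g_i,$$
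where $g,g_0,\dots,g_m\in H^\infty(B_Z)$ and the functionals $y_i^*$ depend only on $y$. Evaluate at $rx$ and integrate with respect to $\mu_n$.

- The first term vanishes, since $Q=1$ on $\Sigma_n$.
- The second tends to $0$ as $n\to\infty$, by Lemma 4(b).
- The others tend to $0$, because the restriction of $y_i^*$ to the block $\ell_2^n$ tends to $0$ in norm.

This is a contradiction. Hence some $\varphi\in M_0$ has $\varphi(Q)=r^2$, and its restriction is a character of $A_u(B_Z)$ with the same properties. For either algebra, $\hat Q(M_0)$ is compact, contains $\mathbb D$, and lies in $\overline{\mathbb D}$. ∎

## 7. Proof of Theorem D

Keep the notation of Section 6, and let $X$ be infinite-dimensional.

**Coordinates.** There is an infinite biorthogonal system $(e_i,e_i^*)_{i\ge0}$ with $\|e_i\|=\|e_i^*\|=1$. This theorem of Day follows from the Krein–Krasnosel'skii–Milman lemma [11, Lemma IV.2.3]: a subspace of dimension greater than that of a finite-dimensional subspace $V$ contains a unit vector at distance $1$ from $V$. Indeed, choose a unit vector $e_i\in\bigcap_{k<i}\ker e_k^*$ at distance $1$ from the span of its predecessors, and obtain $e_i^*$ by Hahn–Banach.

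Set $e_0$ aside. Split the remaining vectors into blocks $u_j,e_{j,1},\dots,e_{j,n_j}$, where $n_j=n_0+j$ and $j\ge1$. Let $\ell_j$ be the functional corresponding to $u_j$. Define $J_j:H_{n_j}\to X$ and $P_j:X\to H_{n_j}\subset Z$ by
$$J_j(\lambda,y)=\lambda e_0+\frac a{\sqrt{n_j}}\sum_iy_ie_{j,i},\qquad P_jx=\Big(e_0^*(x),\ \frac{\sqrt{n_j}}a\big(e_{j,i}^*(x)\big)_i\Big).$$
Then $P_jJ_j=\mathrm{id}$, and $\|J_jz\|\le2a$ for $z\in\Sigma_{n_j}$.

**The norm.** Choose positive integers $k_j$ with $\|P_j\|_{X\to Z}\le ak_j$, and put
$$\|x\|'=\max\Big\{\frac{\|x\|}{1+2a},\ \ \sup_j|\ell_j(x)|,\ \ \sup_j\frac{k_j|\ell_j(x)|+\|P_jx\|_Z}{k_j+1}\Big\}.$$
We have $\|x\|/(1+2a)\le\|x\|'\le(1+a)\|x\|$, so this norm is $\varepsilon$-close to the original one for small $a$. Let $B'$ be its open unit ball.

For $x\in B'$, the arithmetic–geometric mean inequality gives $|\ell_j(x)|^{k_j}\|P_jx\|_Z\le1$. Thus $\ell_j(x)^{k_j}P_jx\in D$, and its first coordinate has modulus at most $|e_0^*(x)|$. By Lemma 4(a), the polynomials
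$$f^{(j)}(x)=Q\big(\ell_j(x)^{k_j}P_jx\big)$$
satisfy $|f^{(j)}|\le1$ on $B'$ and $|f^{(j)}|\le1-\delta$ on $B'\cap\{|e_0^*|\le\delta\}$.

**Interpolation.** Choose $0<r<1$ with $r^2>1-\delta/2$. Choose a $(\delta/2)$-rapid sequence with $t_j\ge r$ and $t_j^{k_j}\to1$.

Let $z\in\Sigma_{n_j}$ and $|\zeta|<1$. Put $x=t_ju_j+\zeta J_jz$ and $s=\max(t_j,|\zeta|)$. Then $\|x\|\le(1+2a)s$, $\ell_j(x)=t_j$ and $P_jx=\zeta z$. For $i\ne j$, we have $\ell_i(x)=0$ and $\|P_ix\|_Z/(k_i+1)\le a\|x\|\le s$. Hence
$$\|t_ju_j+\zeta J_jz\|'\le\max(t_j,|\zeta|).\tag{10}$$

The sets $E_j=t_ju_j+rJ_j\Sigma_{n_j}$ therefore satisfy (4) for the new norm. On $E_j$ we have $f^{(j)}=t_j^{2k_j}r^2$. Lemma 3 gives $f\in H^\infty(B')$ such that
$$\sup_{E_j}|f-r^2|\to0,\qquad |f|\le1-\delta/2\ \text{ on }B'\cap\{|e_0^*|\le\delta\}.\tag{11}$$

**The missing cluster value.** Suppose $1=(f-r^2)g_0+e_0^*g$ in $H^\infty(B')$. Evaluate at $t_ju_j+rJ_jz$ and integrate with respect to $\mu_{n_j}$. The first term tends to $0$ by (11). The second tends to $0$ by Lemma 4(b), which applies to $z\mapsto g(t_ju_j+J_jz)$ because of (10). This is a contradiction.

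So there is a character $\varphi$ with $\varphi(f)=r^2$ and $\varphi(e_0^*)=0$. Put $x^{**}=\varphi|_{X^*}$. Along any net converging weak-star to $x^{**}$ we have $e_0^*\to0$. By (11),
$$r^2\in\hat f(M_{x^{**}})\setminus Cl(f,x^{**}).$$

**The polynomial problem.** In the polynomial cluster value problem [13, 14], convergence of nets to $x^{**}$ and membership in the fiber are tested on all continuous polynomials, through their Aron–Berner extensions, rather than on $X^*$.

On $c_0$, every continuous polynomial is a uniform limit on bounded sets of polynomials in finitely many linear functionals (Bogdanowicz and Pełczyński; see [6]). This property is unchanged by renorming. For a renormed $c_0$, the polynomial cluster sets and fibers therefore coincide with the ordinary ones, and the same function $f$ is a counterexample. ∎
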